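# Massless Pauli–Fierz Hamiltonians at arbitrary coupling: absence of excited states and asymptotic completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a finite-level atom coupled linearly to a massless Bose field. Golénia showed that its excited eigenvalues disappear if the coupling is small, the form factor is sufficiently regular, and the Fermi golden rule holds. For irreducible couplings satisfying a linear independence condition, including the spin-boson model and dipole couplings, we remove all three assumptions: at every nonzero coupling, the spectrum above the ground state energy is purely absolutely continuous. For arbitrary matrix-valued form factors we prove two further results. One square-integrable derivative suffices to exclude singular continuous spectrum at every coupling and to justify the golden rule. Under a mild infrared condition, asymptotic completeness holds at every coupling.

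## 1. Introduction

### 1.1 The model

Let $\mathcal K$ be a finite-dimensional Hilbert space and $K=K^*\in B(\mathcal K)$. Let $\mathfrak h=L^2((0,\infty),dr;\mathfrak g)$ with $\mathfrak g$ a separable Hilbert space, and let $\omega$ be multiplication by $r$. The space $L^2(\mathbb R^d)$ with $\omega=|k|$ takes this form in polar coordinates, with $\mathfrak g=L^2(S^{d-1})$.

On the Fock space $\mathcal F=\Gamma(\mathfrak h)$, with vacuum $\Omega$, put
$$H_f=d\Gamma(\omega),\qquad N=d\Gamma(1),\qquad \phi(f)=a(f)+a^*(f),\qquad W(f)=e^{i\phi(f)}.$$
Scalar products are antilinear in the first variable, and $f_t=e^{-it\omega}f$.

Expanding in a basis of Hermitian matrices, every form factor $\alpha\in B(\mathcal K,\mathcal K\otimes\mathfrak h)$ can be written as $\alpha=\sum_{j=1}^mD_j\otimes g_j$ with $D_j=D_j^*$ and $g_j\in\mathfrak h$. The Hamiltonian on $\mathcal H=\mathcal K\otimes\mathcal F$ is
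$$H=H_\lambda=K+H_f+\lambda\sum_{j=1}^mD_j\otimes\phi(g_j),\qquad\lambda\in\mathbb R .$$
Up to a factor $\sqrt2$ in $\lambda$, this is the model of [Go]. We always assume

**(I0)** $\omega^{-1/2}g_j\in\mathfrak h$ for all $j$.

Then $H$ is self-adjoint on $D(H_f)$ and $E_0=\inf\sigma(H)$ is finite.

Write $H^s_0$ for the closure of $C_c^\infty((0,\infty);\mathfrak g)$ in the Sobolev norm of order $s$. If all $g_j\in H^1_0$, then $\alpha(r)$ is continuous and $\alpha(0)=0$. The golden rule hypothesis of [Go] at an eigenvalue $E$ of $K$ then reads

**(FGR)** $\displaystyle\sum_{k\in\sigma(K),\,k<E}\|1_{\{k\}}(K)\,\alpha(E-k)u\|^2>0$ for all $0\ne u\in\ker(K-E)$.

### 1.2 Previous results

*Small coupling.* The disappearance of excited eigenvalues under the golden rule was proved in various settings in [HS, BFS, BFSS, DJ]. Dereziński and Jakšić [DJ] require essentially $g_j\in H^s_0$ with $s>1$. Golénia [Go, Theorems 1.1 and 1.2] assumes (I0), (FGR), small $\lambda\neq0$, and

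- (I1a) $g_j\in H_0^1$ and $\omega^{-1/2}\partial_rg_j\in\mathfrak h$.

He excludes eigenvalues near $E$ if, in addition, one of the following holds:

- (I1b) $\omega^{-a}g_j\in\mathfrak h$ for some $a>1$;
- (I2) $g_j$ lies in the closure of $C_c^\infty$ in the Besov space $B^1_{2,1}$.

Under (I2) he also obtains a limiting absorption principle and absence of singular continuous spectrum near $E$.

*Arbitrary coupling.* For form factors with two derivatives, Georgescu, Gérard and Møller [GGM] prove local finiteness of the point spectrum and a limiting absorption principle away from it. Faupin, Møller and Skibsted [FMS] prove that an embedded eigenvalue is unstable under perturbations satisfying a golden rule condition on its eigenvectors. Neither result decides whether excited eigenvalues exist. That question and asymptotic completeness both appear in Møller's list of problems on fully coupled systems [M].

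*Scattering.* Asymptotic completeness for massive bosons is due to Dereziński and Gérard [DG1]. Partial results for massless bosons are in [Ge, DG2]. For the massless spin-boson model it was proved by Faupin and Sigal (see [FS]) and by De Roeck, Griesemer and Kupiainen [DGK], building on [DK]. These proofs need small coupling and the golden rule.

### 1.3 New results

Let $G(r)=(\langle g_i(r),g_j(r)\rangle_{\mathfrak g})_{i,j}$ be the Gram matrix of the coupling functions. Consider the condition

**(N)** There is an open set $S\subset(0,\infty)$ with $0\in\overline S$ such that $G(r)$ is invertible for a.e. $r\in S$ and $\|G^{-1}\|\in L^1_{\rm loc}(S)$.

For $\alpha=D\otimes g$ with $\|g(r)\|$ continuous, (N) says only that $g$ does not vanish identically on any interval $(0,\varepsilon)$. The same is true of dipole couplings $g_j(r)=\rho(r)Y_j$, with $\rho$ continuous and $Y_j\in\mathfrak g$ linearly independent.

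Call the coupling *irreducible* if $K,D_1,\dots,D_m$ have no common invariant subspace other than $0$ and $\mathcal K$.

**Theorem 1.** *Assume (N) and let $\lambda\ne0$. Then $H_\lambda$ has no singular continuous spectrum. If the coupling is irreducible, $H_\lambda$ has no eigenvalue in $(E_0,\infty)$.*

No smallness, differentiability or golden rule is assumed. For example, the theorem applies in $d=3$ to $\sigma_z+H_f+\lambda\sigma_x\otimes\phi(g)$ with $g(k)=|k|^\nu1_{|k|\le\Lambda}$, for all $\nu>-1$, $\Lambda>0$ and $\lambda\neq0$. This includes the physical exponent $\nu=-1/2$. It also includes cutoffs far below the level spacing, where the golden rule fails.

The next two theorems assume neither (N) nor irreducibility.

**Theorem 2.** *Assume $g_j\in H^1_0$ for all $j$.*

*(a) For every $\lambda$, the operator $H_\lambda$ has no singular continuous spectrum, and the span $\mathcal H_{\rm pp}$ of its eigenvectors is a finite-dimensional subspace of $D(N^{1/2})$.*

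*(b) Let $\Delta\subset\mathbb R$ be closed, and assume (FGR) at every eigenvalue of $K$ in $\Delta$. Then for all sufficiently small $\lambda\ne0$, the spectrum of $H_\lambda$ in $\Delta$ is purely absolutely continuous.*

Thus Golénia's conclusions on eigenvalues and singular continuous spectrum hold without (I1b), without (I2), and without the second half of (I1a).

For scattering theory we assume

**(R)** $g_j\in H^2_{\rm loc}((0,\infty);\mathfrak g)$, and for some $\mu>0$,
$$\int_0^\infty\min(r,1)^{2(k-1-\mu)}\,\|\partial_r^kg_j(r)\|^2\,dr<\infty,\qquad k=0,1,2 .$$

This condition implies $g_j\in H^1_0$. It contains the class of form factors of [DGK]. In $d=3$ it allows $|k|^\nu$ times a smooth cutoff for every $\nu>-1/2$.

**Theorem 3 (asymptotic completeness).** *Assume (R). For every $\lambda\in\mathbb R$, the limits*
$$\mathcal W^\pm\big(\varphi\otimes W(f)\Omega\big)=\lim_{t\to\pm\infty}e^{itH}W(f_t)e^{-itH}\varphi,\qquad\varphi\in\mathcal H_{\rm pp},\ f\in\mathfrak h,$$
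*define unitary operators $\mathcal W^\pm:\mathcal H_{\rm pp}\otimes\mathcal F\to\mathcal H$, and $H\mathcal W^\pm=\mathcal W^\pm(H\otimes1+1\otimes H_f)$.*

Theorem 1 also extends the resolvent estimate of [Go, Theorem 1.2] to all couplings and all energies above $E_0$. Let $b$ be the square root of the Dirichlet Laplacian in $r$, and put $\mathcal P_s=(d\Gamma(b)+1)^{-s}(N+1)^{1/2}$.

**Corollary 4.** *Assume (N), irreducibility and $\lambda\ne0$.*

*(i) Under (R), $H_\lambda$ is unitarily equivalent to a finite direct sum of copies of $E_0+H_f$.*

*(ii) Let all $g_j\in H_0^2$, let $J\subset(E_0,\infty)$ be a compact interval, and let $s\in(\frac12,1]$. As $y\downarrow0$, the operators $\mathcal P_s^*(H_\lambda-x\mp iy)^{-1}\mathcal P_s$ converge in norm, uniformly in $x\in J$. The limits are Hölder continuous in $x$ of order $s-\frac12$.*

*Proof.* Part (i) follows from Theorems 1–3. The limiting absorption principle of [GGM] is the conclusion of (ii), at any coupling, for compact intervals containing no eigenvalue. Its hypotheses, restated in [FMS, §2.1], hold when $g_j$, $r^{-2}g_j$, $r^{-1}\partial_rg_j$ and $\partial_r^2g_j$ lie in $\mathfrak h$. For $g_j\in H_0^2$ this follows from Hardy's inequality. By Theorem 1, $J$ contains no eigenvalue. ∎

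We do not lower the regularity needed for the limiting absorption principle.

### 1.4 Role of the hypotheses

- If $K$ commutes with $D$ and $g/\omega\in\mathfrak h$, the model $\alpha=D\otimes g$ is a direct sum of displaced free fields. It generally has excited eigenvalues, so irreducibility is needed in Theorem 1.
- If $g$ vanishes on $(0,\varepsilon)$ and the first gap of $K$ is smaller than $\varepsilon$, the first excited level survives at small coupling. This follows from regular perturbation theory after factoring out the modes $r<\varepsilon$. So $0\in\overline S$ is needed.
- In the rotating wave model $\alpha=\sigma_-\otimes g$, the two coupling functions are proportional. The uncoupled ground state remains an eigenvector for all $\lambda$, and it is an excited state for large $\lambda$. So linear independence cannot simply be dropped from (N).
- For $\dim\mathcal K=1$, $d=3$ and $\nu=-1/2$, the coupled Hamiltonian has no eigenvector [D]. So the range $\nu>-1/2$ in Theorem 3 is sharp.

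### 1.5 Methods

For Theorem 1 we show that no product of the operators $e^{itH}D_je^{-itH}$ can lower the energy of a vector in the singular subspace. The argument uses asymptotic fields [DG1, DG2] and spectral subspaces in the sense of Arveson [A]. It is similar in spirit to the derivation of equilibrium conditions from stability in [HKT].

For Theorem 3 we show that the system returns locally to a bound state, and that the radiation already emitted cannot excite it again. The second step needs no bound on the number of emitted bosons. We borrow the auxiliary negative-frequency bosons of [DJ] and the partition of Fock space of [DG1]. Local relaxation also appears in [DGK], where it comes from a weak-coupling expansion.

## 2. Preliminaries

We absorb $\lambda$ into the $g_j$, except in the proof of Theorem 2(b). Let $P(\cdot)$ be the spectral measure of $H$. Let $Q$ be the projection onto its singular subspace, that is, pure point plus singular continuous. Put
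$$A(t)=e^{itH}Ae^{-itH},\qquad \langle x\rangle=(1+x^2)^{1/2},\qquad \mathcal D=D(H_f^{1/2})=D(\langle H\rangle^{1/2}).$$

Let $\mathfrak h_c$ consist of the $f\in\mathfrak h$ with compact support in $(0,\infty)$. For such $f$, the operators $a(f_t),a^*(f_t):\mathcal D\to\mathcal H$ and $W(f_t):\mathcal D\to\mathcal D$ are bounded uniformly in $t$. Set
$$a_t(f)=e^{itH}a(f_t)e^{-itH},\qquad W_t(f)=e^{itH}W(f_t)e^{-itH}.$$
Differentiating matrix elements between vectors of $D(H)$ gives the usual Heisenberg equations:
$$a_t(f)=a(f)-i\sum_j\int_0^t\langle f_s,g_j\rangle D_j(s)\,ds\quad\text{on }\mathcal D,\tag{1}$$
$$\partial_tW_t(f)=2i\sum_j\operatorname{Im}\langle f_t,g_j\rangle\,D_j(t)\,W_t(f).\tag{2}$$
Operator integrals and derivatives are understood strongly. For $A\in B(\mathcal K)$, the operator $A(t)$ preserves $\mathcal D$ and commutes with $a_t(f)$.

Let $\mathsf a$ be the pointwise annihilation operator. Thus $(\mathsf a\psi)(r)\in\mathfrak g\otimes\mathcal H$, and
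$$a(f)=(\langle f|\otimes1)\mathsf a,\qquad\|\mathsf a\psi\|=\|N^{1/2}\psi\|,\qquad\|\omega^{1/2}\mathsf a\psi\|=\|H_f^{1/2}\psi\|.$$
For real $\chi\in C_c^\infty(0,\infty)$, equation (1) gives
$$Y_t:=e^{it(\omega+H)}\chi\mathsf a\,e^{-itH}=\chi\mathsf a-i\sum_j\int_0^t(e^{is\omega}\chi g_j)\otimes D_j(s)\,ds.\tag{3}$$
The operators $Y_t:\mathcal D\to\mathfrak h\otimes\mathcal H$ are uniformly bounded.

For a bounded function $c$ on $\mathbb R$, let $\operatorname{sp}c$ be the support of its distributional Fourier transform, normalized by $\operatorname{sp}e^{i\nu t}=\{\nu\}$. We use two facts.

**(F1)** *If $A$ is bounded, $\varphi\in\operatorname{Ran}P(I)$ and $\psi\in\operatorname{Ran}P(J)$, then $\operatorname{sp}\langle\varphi,A(\cdot)\psi\rangle\subset\overline{I-J}$.*

For finite-rank $A$ this follows from the spectral theorem. The general case follows by bounded strong approximation.

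**(F2)** *If $c$ vanishes on a half-line and $\operatorname{sp}c\ne\mathbb R$, then $c=0$ a.e.*

Multiply $c$ by a nonzero Schwartz function with sufficiently small compact spectrum. The Fourier transform of the product lies in a Hardy space and vanishes on an interval, so it is zero. The multiplier is analytic, so its zeros are isolated.

**Lemma 5.** *Let $f\in\mathfrak h_c$ and $t\to\pm\infty$.*

*(a) If $\psi\in\mathcal D\cap\operatorname{Ran}Q$, then $a_t(f)\psi\to0$ weakly.*

*(b) If $I$ is closed, $J$ is compact and $(J-I)\cap\operatorname{supp}f=\emptyset$, then $\|P(I)a(f_t)P(J)\|\to0$.*

*Proof.* (a) Take $\chi=1$ on $\operatorname{supp}f$, so that $a_t(f)=(\langle f|\otimes1)Y_t$. By (3) and the Riemann–Lebesgue lemma, $Y_{t+s}-Y_t\to0$ weakly for each $s$. Hence every weak limit point $Y$ of $Y_t\langle H\rangle^{-1/2}$ satisfies $e^{is(\omega+H)}Y=Ye^{isH}$. The operator $\omega+H$ on $\mathfrak h\otimes\mathcal H$ is purely absolutely continuous, because $\omega$ is. Therefore $YQ=0$.

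(b) Choose a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $\operatorname{supp}f$, with support disjoint from $J-I$. Write $\chi(r)=\int k(s)e^{-isr}ds$. By (F1),
$$\int k(s)\,P(I)e^{isH}a(f_t)e^{-isH}P(J)\,ds=0.$$
By (1), the difference $e^{isH}a(f_t)e^{-isH}-a(f_{t-s})$ has norm at most $C|s|$. By the Riemann–Lebesgue lemma, this norm tends to zero for each fixed $s$. Since $\int k(s)a(f_{t-s})\,ds=a(f_t)$, dominated convergence proves (b). ∎

## 3. Proof of Theorem 1

The space $\mathcal K$ is an orthogonal sum of irreducible invariant subspaces, and $H$ decomposes accordingly. We may therefore assume irreducibility. We must show that $QP((E_0,\infty))=0$.

For open $O\subset(0,\infty)$, let $\mathcal A(O)$ be the space of bounded operators $A$ with the following property: each $(x,y)\in\mathbb R^2$ with $y-x\in O$ has a neighbourhood $I\times J$ such that
$$P(I)AQP(J)=0 .$$
Thus $A$ cannot lower the energy of a singular vector by an amount in $O$. This space is invariant under $A\mapsto A(t)$. Put $\mathcal A_+=\mathcal A((0,\infty))$. A covering argument shows that
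$$P((-\infty,y))\,AQ\,P([y,\infty))=0\qquad(A\in\mathcal A_+,\ y\in\mathbb R).\tag{4}$$

### Step 1. Each $D_j$ lies in $\mathcal A(S)$

For a.e. $r\in S$, let $(g_j^\#(r))$ be the basis dual to $(g_j(r))$ in their span. Then $\|g_j^\#(r)\|^2=(G(r)^{-1})_{jj}$. For $\eta\in C_c^\infty(S)$, condition (N) gives $f=\bar\eta g_j^\#\in\mathfrak h_c$, and
$$\langle f_t,g_l\rangle=\delta_{jl}h(t),\qquad h(t)=\int e^{itr}\eta(r)\,dr .$$
Since $h$ is a Schwartz function, (1) shows that on $\mathcal D$, for any $t_0$,
$$a^\pm(f):=\lim_{t\to\pm\infty}a_t(f)=a_{t_0}(f)-i\int_{t_0}^{\pm\infty}h(t)D_j(t)\,dt.\tag{5}$$
Both limits vanish on $\mathcal D\cap\operatorname{Ran}Q$ by Lemma 5(a). Subtracting them gives $\int h(t)D_j(t)Q\,dt=0$.

Let $I,J$ be compact intervals with $J-I\subset S$, and take $\eta=1$ near $J-I$. By (F1),
$$0=\int h(t)\,P(I)D_j(t)QP(J)\,dt=2\pi\,P(I)D_jQP(J).$$

### Step 2. A commutator lemma

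**Lemma 6.** *Suppose $A=A_1(t_1)\cdots A_n(t_n)\in\mathcal A(O)$, where $A_k\in B(\mathcal K)$. Every $(x,y)$ with $y-x\in O+S$ has a neighbourhood $I\times J$ such that*
$$P(I)[D_j(t),A]QP(J)=0\qquad\text{for all }t\ge\max_kt_k\text{ and all }j.$$

*Proof.* Choose $r_0\in S$ with $y-x-r_0\in O$. Put $I=[x-\delta,x+\delta]$ and $J=[y-\delta,y+\delta]$. For small $\delta$ we have $(r_0-\delta,r_0+\delta)\subset S$ and
$$P([x+r_0-3\delta,\,x+r_0+3\delta])\,AQP(J)=0.\tag{6}$$

Let $\varphi\in\operatorname{Ran}P(I)$ and $\psi\in\operatorname{Ran}QP(J)$. Take $f,h$ as in Step 1, with $\eta$ supported in $(r_0-\delta,r_0+\delta)$. By (6) and Lemma 5(b), we have $\langle\varphi,a^+(f)A\psi\rangle=0$. Here we approximate $A\psi$ in $\mathcal D$ by its spectral cutoffs. We also have $a^+(f)\psi=0$.

Apply (5) with $t_0=t_k$ to the $k$-th factor of $A$. This gives $[a^+(f),A]=-i\int h(t)B(t)\,dt$ on $\mathcal D$, where
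$$B(t)=\sum_k1_{t>t_k}\,A_1(t_1)\cdots[D_j(t),A_k(t_k)]\cdots A_n(t_n).$$
Hence the bounded function $c(t)=\langle\varphi,B(t)\psi\rangle$ satisfies $\int hc=0$ for all such $\eta$. So $\operatorname{sp}c$ omits an interval. Since $c$ vanishes for $t<\min t_k$, (F2) gives $c=0$ a.e.

For $t>\max t_k$ we have $B(t)=[D_j(t),A]$. The lemma follows by continuity in $t$. ∎

### Step 3. Each $D_j$ lies in $\mathcal A_+$

Let $S_n=S+\dots+S$, with $n$ terms. These sets are open. Since $S$ contains arbitrarily small numbers, $S_n\subset S_{n+1}$.

Their union is $(0,\infty)$. Indeed, given $x>0$, choose an interval $(u,v)\subset S\cap(0,x)$ and $s\in S$ with $s<v-u$. Then $x-ns\in(u,v)$ for some $n$.

Equip $B(\mathcal K)$ with the Hilbert–Schmidt scalar product, and define
$$\mathcal LA=\sum_l[D_l,[D_l,A]].$$
This operator is self-adjoint and nonnegative. Its kernel is the commutant $\mathcal C$ of the $D_l$. The orthogonal projection onto $\mathcal C^\perp$ equals $p(\mathcal L)$ for a polynomial $p$ with $p(0)=0$.

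By Lemma 6 with $n=1$ and $t=t_1=0$, the map $p(\mathcal L)$ sends matrices in $\mathcal A(S_k)$ into $\mathcal A(S_{k+1})$. Since it fixes $\mathcal C^\perp$, iteration gives
$$\mathcal C^\perp\cap\mathcal A(S)\subset\mathcal A_+ .\tag{7}$$

Write $D_j=p(\mathcal L)D_j+Z$ with $Z\in\mathcal C$. Both terms lie in $\mathcal A(S)$, and the first lies in $\mathcal A_+$ by (7). It remains to treat $Z$.

Since $Z\in\mathcal C$, we have $[K,Z]=[H,Z]$, so this matrix lies in $\mathcal A(S)$. Moreover $Z$ is a polynomial in the $D_l$, so it commutes with $\mathcal C$. For $M\in\mathcal C$ this gives
$$\operatorname{tr}(M^*[K,Z])=\operatorname{tr}(K[Z,M^*])=0 .$$
Thus $[H,Z]\in\mathcal A_+$ by (7).

Let $I,J$ be compact intervals with $\max I<\min J$. By (4) applied to $[H,Z]$, the operator $P(I)ZQP(J)$ commutes with $H$, and hence with $P(I)$. It therefore vanishes. So $Z\in\mathcal A_+$.

### Step 4. Every product of operators $D_j(t)$ lies in $\mathcal A_+$

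We use induction on the number of factors. Let $A\in\mathcal A_+$ be such a product and let $x<y$. Apply Lemma 6 with $O=(0,\infty)$, for which $O+S=O$. We may take $I=[x-\delta,x+\delta]$ and $J=[y-\delta,y+\delta]$ with $4\delta<y-x$.

For $\varphi\in\operatorname{Ran}P(I)$ and $\psi\in\operatorname{Ran}QP(J)$, the functions
$$c_1(t)=\langle\varphi,D_j(t)A\psi\rangle,\qquad c_2(t)=\langle A^*\varphi,D_j(t)\psi\rangle$$
then agree for large $t$. By (4), both $A\psi$ and $D_j(t)\psi$ lie in $\operatorname{Ran}P([y-\delta,\infty))$. So (F1) gives
$$\operatorname{sp}c_1\subset(-\infty,\,x-y+2\delta],\qquad\operatorname{sp}c_2\subset[-2\delta,\infty).$$
These two sets are separated by a gap. By (F2), $c_1=c_2$. As their spectra are disjoint, both functions vanish. Hence $D_j(t)A\in\mathcal A_+$ for all $t$.

### Step 5. Irreducibility

Fix $E>E_0$. Let $\mathcal M$ be the smallest closed subspace that contains $\operatorname{Ran}QP([E,\infty))$ and is invariant under all $D_j(t)$. Its projection $\Pi$ commutes with $H$ and with all $D_j(t)$. By Step 4 and (4), $\Pi\le P([E,\infty))$. We will show that $\Pi=0$.

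*Claim 1. For $f\in\mathfrak h_c$, the operator $a(f)$ maps $\mathcal M\cap\mathcal D$ into $\mathcal M$.*

By (1), the bounded operator $a(f)-a_t(f)$ preserves $\mathcal M$. Since $\mathcal M$ is weakly closed, Lemma 5(a) gives $a(f)\psi\in\mathcal M$ for $\psi\in\mathcal D\cap\operatorname{Ran}QP([E,\infty))$.

Next, suppose $\xi\in\mathcal M\cap\mathcal D$ and $a(f)\xi\in\mathcal M$. Then $a_t(f)D_j(t)\xi=D_j(t)a_t(f)\xi\in\mathcal M$, so $a(f)D_j(t)\xi\in\mathcal M$.

Thus $a(f)$ maps a dense subspace of $\mathcal M$ into $\mathcal M$. Consequently $a^*(f)$ maps $\mathcal M^\perp\cap\mathcal D$ into $\mathcal M^\perp$. Since $\mathcal M^\perp\cap\mathcal D$ is dense in $\mathcal M^\perp$, the claim follows.

*Claim 2. Put $P_x=P((-\infty,x])$. For $f\in\mathfrak h_c$, $x<E$ and $y\in\mathbb R$,*
$$\theta(x,y):=\limsup_{t\to\infty}\ \sup_{0\le s\le1}\|P_xW(sf_t)\Pi P_y\|=0.$$

Let $V(s)=e^{s^2\|f\|^2/2}W(sf_t)$. As forms on $\mathcal D$, we have $V'=i(a^*(f_t)V+Va(f_t))$. Since $P_x\Pi=0$,
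$$P_xV(s)\Pi P_y=i\int_0^s\Big[(a(f_t)P_x)^*\,V(\sigma)\Pi P_y+P_xV(\sigma)\,a(f_t)\Pi P_y\Big]d\sigma.$$
Choose $\varepsilon>0$ with $\operatorname{supp}f\subset(\varepsilon,\infty)$. By Lemma 5(b) and Claim 1, in norm as $t\to\infty$,
$$a(f_t)P_x=P_{x-\varepsilon}\,a(f_t)P_x+o(1),\qquad a(f_t)\Pi P_y=\Pi P_{y-\varepsilon}\,a(f_t)\Pi P_y+o(1).$$
Hence
$$\theta(x,y)\le C_{x,y}\big(\theta(x-\varepsilon,y)+\theta(x,y-\varepsilon)\big).$$
Since $\theta(x,y)=0$ when $\min(x,y)<E_0$, finitely many iterations prove the claim.

Now choose $x\in(E_0,E)$ and a unit vector $\varphi\in\operatorname{Ran}P_x$. By (2), and because $\Pi$ commutes with all $D_j(t)$, the norm $\|\Pi W_t(f)\varphi\|$ is independent of $t$. So
$$\|\Pi W(f)\varphi\|\le\|P_y\Pi W(f_t)P_x\|+\|(1-P_y)W(f_t)P_x\|.$$
The first term tends to zero as $t\to\infty$, by Claim 2 applied to $-f$. The second is $O(y^{-1/2})$ as $y\to\infty$, uniformly in $t$. Thus $\Pi W(f)\varphi=0$ for all $f\in\mathfrak h_c$.

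These Weyl operators span a strongly dense subalgebra of $B(\mathcal F)$. Therefore $\Pi(1\otimes B)\varphi=0$ for all $B\in B(\mathcal F)$. Taking $B$ of rank one shows that
$$\mathcal K_1=\{u\in\mathcal K:\ \Pi(u\otimes\mathcal F)=0\}$$
is nonzero. It is invariant under the $D_j$, since they commute with $\Pi$. It is invariant under $K$, because for $u\in\mathcal K_1$ and $\xi\in D(H_f)$,
$$Ku\otimes\xi=H(u\otimes\xi)-u\otimes H_f\xi-\sum_jD_ju\otimes\phi(g_j)\xi\in\ker\Pi .$$
By irreducibility $\mathcal K_1=\mathcal K$, so $\Pi=0$. Hence $QP([E,\infty))=0$ for every $E>E_0$. ∎

## 4. Proof of Theorem 2

### The position representation

Embed $\mathfrak h$ in $\tilde{\mathfrak h}=L^2(\mathbb R,dr;\mathfrak g)$ by extension by zero. Then $\tilde{\mathcal F}=\Gamma(\tilde{\mathfrak h})=\mathcal F\otimes\mathcal F_-$, where $\mathcal F_-$ carries the negative frequencies. We identify $\mathcal H$ with the subspace $\mathcal H\otimes\Omega$ of $\tilde{\mathcal H}=\mathcal K\otimes\tilde{\mathcal F}$.

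Identify $\tilde{\mathfrak h}$ with $L^2(\mathbb R,dx;\mathfrak g)$ through
$$\check f(x)=(2\pi)^{-1/2}\int e^{irx}f(r)\,dr .$$
Free evolution becomes the translation $\check f(x-t)$. Write $\mathsf b$ for $\mathsf a$ in this representation.

Since $g_j\in H_0^1$, the function $v(x)=\sum_j\|D_j\|\,\|\check g_j(x)\|$ satisfies $\langle x\rangle v\in L^2$. In particular $v\in L^1$. Define uniformly bounded operators from $\mathcal H$ to $\mathfrak g\otimes\mathcal H$ by
$$\beta^\pm(x)=i\sum_j\int_0^{\pm\infty}\check g_j(x+s)\otimes D_j(s)\,ds,\qquad X(x)=\beta^+(x)-\beta^-(x).$$
Put $(\beta\psi)(x)=\beta^\pm(x)\psi$ for $\pm x>0$.

**Lemma 7.** *(a) The operator $\beta:\mathcal H\to\tilde{\mathfrak h}\otimes\mathcal H$ is bounded, with $\|\beta\|\le2\|xv\|_2$. If projections $p_n$ on $\tilde{\mathfrak h}$ tend strongly to $1$, then $\|(1-p_n)\beta\|\to0$.*

*(b) For $\psi\in\mathcal D$, we have $X(x)\psi\to0$ as $|x|\to\infty$.*

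*Proof.* (a) Let $\gamma(x)=\int_x^\infty v$ for $x>0$, and $\gamma(x)=\int_{-\infty}^xv$ for $x<0$. Then $\|(\beta\psi)(x)\|\le\gamma(x)\|\psi\|$. Hardy's inequality gives $\|\gamma\|_2\le2\|xv\|_2$. In particular $\|1_{|x|>\ell}\beta\|\to0$ as $\ell\to\infty$.

For fixed $\ell$,
$$1_{(0,\ell)}\beta=i\sum_j\int_0^\infty e_{j,s}\otimes D_j(s)\,ds,\qquad e_{j,s}=1_{(0,\ell)}\,\check g_j(\cdot+s).$$
We have $\int_0^\infty\langle s\rangle^2\|e_{j,s}\|^2ds\le\ell\|\langle x\rangle\check g_j\|^2$, so $\|e_{j,s}\|$ is integrable in $s$. Dominated convergence gives $\|(1-p_n)1_{(0,\ell)}\beta\|\to0$. The interval $(-\ell,0)$ is treated in the same way.

(b) By Hardy's inequality, the $g_j$ can be approximated in $H^1$ by $\chi g_j$ with real $\chi\in C_c^\infty(0,\infty)$. Let $X_\chi$ be defined like $X$, with $\chi g_j$ in place of $g_j$ and the same $D_j(s)$. Since $\|\check g\|_1\le C\|g\|_{H^1}$, the $X_\chi$ approximate $X$ uniformly in $x$.

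By (3), $X_\chi(\cdot)\psi$ is the pointwise limit, as $t\to\infty$, of $(Y_{-t}-Y_t)\psi$ in the position representation. It lies in $L^2$ by Fatou's lemma. It is also uniformly continuous, so it tends to zero at infinity. ∎

For a finite-rank projection $p$ on $\tilde{\mathfrak h}$, the projection $F_{p,n}=1_{\mathcal K}\otimes\Gamma(p)1_{N\le n}$ has finite rank. It satisfies $1-F_{p,n}\le d\Gamma(1-p)+N/n$, that is,
$$\|(1-F_{p,n})\psi\|^2\le\|(1-p)\mathsf b\psi\|^2+n^{-1}\|\mathsf b\psi\|^2.\tag{8}$$

### Proof of Theorem 2(a)

Let $\psi\in\mathcal D\cap\operatorname{Ran}Q$ and $f\in C_c^\infty(\mathbb R\setminus\{0\};\mathfrak g)$. Let $t\to\pm\infty$ in (1) and use Lemma 5(a). For both signs we obtain
$$a(1_{r>0}f)\psi=\int\big(\langle\check f(x)|\otimes1\big)\beta^\pm(x)\psi\,dx.\tag{9}$$
So the Fourier transform of $X(\cdot)\psi$ is supported at $0$. By Lemma 7(b), this function vanishes. Thus $\beta^\pm(\cdot)\psi=\beta\psi\in L^2$, and (9) shows that $\psi\in D(N^{1/2})$. We have proved
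$$X(x)\psi=0\ \text{ for all }x,\qquad\mathsf b\psi=\beta\psi.\tag{10}$$

By (8) and Lemma 7(a), there are $p$ and $n$ such that $\|(1-F_{p,n})\psi\|\le\frac12\|\psi\|$ for all these $\psi$. So a finite-rank operator is injective on a dense subspace of $\operatorname{Ran}Q$. Therefore $\operatorname{Ran}Q$ is finite-dimensional, and it is spanned by eigenvectors. ∎

### Proof of Theorem 2(b)

By (a), it suffices to exclude eigenvalues. Suppose $H_{\lambda_n}\psi_n=E_n\psi_n$ with $\|\psi_n\|=1$, $E_n\in\Delta$ and $0\neq\lambda_n\to0$.

By (10) and Lemma 7(a), $\|N^{1/2}\psi_n\|\le C|\lambda_n|$. Along a subsequence, $\psi_n\to u\otimes\Omega$ with $\|u\|=1$. Test the eigenvalue equation against $u'\otimes\Omega$, first for $u'=u$ and then for arbitrary $u'\in\mathcal K$. This shows that $E_n\to E\in\Delta$ and $Ku=Eu$.

Dividing $X(0)\psi_n=0$ by $i\lambda_n$ gives
$$\sum_j\int\check g_j(s)\otimes e^{is(H_{\lambda_n}-E_n)}D_j\psi_n\,ds=0.$$
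Since $e^{isH_{\lambda_n}}\to e^{isH_0}$ strongly, dominated convergence yields
$$\sum_j\int\check g_j(s)\otimes e^{is(K-E)}D_ju\,ds=0.$$
Applying $1_{\{k\}}(K)$ gives $1_{\{k\}}(K)\alpha(E-k)u=0$ for every eigenvalue $k<E$ of $K$. This contradicts (FGR). ∎

## 5. Proof of Theorem 3

Complex conjugation preserves (R) and reverses time, so it suffices to treat $\mathcal W^+$.

### 5.1 Existence

For $f\in C_c^\infty((0,\infty);\mathfrak g)$, the functions $t\mapsto\langle f_t,g_j\rangle$ are integrable. By (2), $W_t(f)$ converges in norm. By Theorem 2, $\mathcal H_{\rm pp}$ is a finite-dimensional subspace of $D(N^{1/2})$. So for $\varphi\in\mathcal H_{\rm pp}$, the map $f\mapsto W_t(f)\varphi$ is continuous uniformly in $t$. Hence the limit exists for all $f\in\mathfrak h$.

Since $f_t\to0$ weakly, $W(f_t)\to e^{-\|f\|^2/2}$ weakly. Together with the Weyl relations, this shows that $\mathcal W^+$ is an isometry. The identity $e^{-isH}W_t(f)=W_{t-s}(f_s)e^{-isH}$ gives the intertwining relation.

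Thus $\mathcal R=\operatorname{Ran}\mathcal W^+$ is closed and invariant under $e^{-isH}$. We must prove that $\mathcal R=\mathcal H$.

### 5.2 A one-particle estimate

For $h\in L^2(\mathbb R,dx;\mathfrak g)$, define the translation-invariant, possibly infinite, norm
$$\|h\|_*=\|h\|_2+\sum_j\int_{\mathbb R}|\langle h,\check g_j(\cdot-s)\rangle|\,ds .$$

**Lemma 8.** *The quantity $\kappa(R)=\sum_j\int_R^\infty\|1_{x>u}\,\check g_j\|_*\,du$ is finite for $R\ge0$. In particular $\kappa(R)\to0$ as $R\to\infty$.*

*Proof.* Let $g$ be one of the $g_j$. Using a smooth dyadic partition of unity, write $g=\sum_{n\ge0}w_n$. Here $w_0$ is supported in $[\frac12,\infty)$, and $w_n$ is supported in $[2^{-n-1},2^{-n+1}]$ for $n\ge1$.

Put $\rho=2^{-n}$. By (R), $\|\partial_r^kw_n\|\le C\rho^{1+\mu-k}$ for $k\le2$. Hence
$$\|\langle\rho x\rangle^2\check w_n\|_2\le C\rho^{1+\mu}\quad(n\ge0),\qquad\|\langle\rho x\rangle^2\partial_x\check w_n\|_2\le C\rho^{2+\mu}\quad(n\ge1).$$
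By Cauchy–Schwarz, $\int|y|^{1/2}\|\check w_n(y)\|\,dy\le C\rho^\mu$. Summing over $n$ gives $|y|^{1/2}\check g_j\in L^1$ for every $j$.

Let $h=1_{x>u}\check w_n$ with $u\ge0$. The same bounds give
$$\|h\|_2\le C\rho^{1+\mu}\langle\rho u\rangle^{-2},\qquad\|h\|_1\le C\rho^{1/2+\mu}\langle\rho u\rangle^{-3/2}.$$
For $n\ge1$, the total variation of $h$ satisfies
$$\operatorname{Var}h\le2\|1_{x>u}\partial_x\check w_n\|_1\le C\rho^{3/2+\mu}\langle\rho u\rangle^{-3/2}.$$
Therefore
$$\|h(\cdot+y)-h\|_1\le\min\big(2\|h\|_1,\,|y|\operatorname{Var}h\big)\le C|y|^{1/2}\rho^{1+\mu}\langle\rho u\rangle^{-3/2}.$$

Since $g_j(0)=0$, we have $\int\check g_j=0$. Thus $\langle h,\check g_j(\cdot-s)\rangle=\int\langle h(s+y)-h(s),\check g_j(y)\rangle\,dy$, and
$$\int|\langle h,\check g_j(\cdot-s)\rangle|\,ds\le\int\|h(\cdot+y)-h\|_1\,\|\check g_j(y)\|\,dy .$$
It follows that $\|h\|_*\le C\rho^{1+\mu}\langle\rho u\rangle^{-3/2}$ for $n\ge1$. For $n=0$ the same bound follows from Young's inequality. Its integral over $u>0$ is $C2^{-n\mu}$, which is summable in $n$. ∎

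### 5.3 Emitted radiation decouples

On $\tilde{\mathcal H}=\mathcal H\otimes\mathcal F_-$ let $\tilde H=H\otimes1+1\otimes d\Gamma(r)$, and on $\tilde{\mathcal F}$ let $L=d\Gamma(r)$. Since $d\Gamma(r)$ is absolutely continuous on $\Omega^\perp$, the eigenvectors of $\tilde H$ are those of $H$. We continue to write $Q$ for the projection onto their span.

The propagator $U(t)=e^{itL}e^{-it\tilde H}$ solves
$$i\partial_tU(t)=\Big(K+\sum_jD_j\otimes\phi\big(\check g_j(\cdot+t)\big)\Big)U(t),\qquad U(0)=1 .$$
For $R>0$, let $U_R(t)$ solve the same equation with $1_{x<R}\,\check g_j(\cdot+t)$ in place of $\check g_j(\cdot+t)$. Both unitary propagators are given by Dyson series. These converge on finite-particle vectors, in the graph norm of every power of $N$, because $\|\phi(h)(N+1)^{-1/2}\|\le2\|h\|$.

Factorize $\tilde{\mathcal F}=\mathcal F_{<R}\otimes\mathcal F_{>R}$ according to position. Then $U_R(t)$ acts trivially on $\mathcal F_{>R}$.

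Let $\psi\in\mathcal D\cap D(N^{1/2})$ be a unit vector of $\mathcal H$, and put $\psi_T=e^{-iTH}\psi$. Letting $\chi\uparrow1$ in (3) shows that $\psi_T\in D(N^{1/2})$ and
$$e^{iTH}(\mathsf b\psi_T)(x+T)=(\mathsf b\psi)(x)-i\sum_j\int_0^T\check g_j(x+s)\otimes D_j(s)\psi\,ds.\tag{11}$$

**Lemma 9.** *For all $t,T\ge0$,*
$$\|(U(t)-U_R(t))\psi_T\|\le C_\psi\,\kappa(R),\qquad\|(U(t)-U_R(t))\Gamma(1_{x<R})\|\le C\kappa(R).$$

*Proof.* Put $h_{j,s}=1_{x>R}\,\check g_j(\cdot+s)$. This is a translate of $1_{x>R+s}\,\check g_j$. The field $\phi(h_{j,s})$ acts on $\mathcal F_{>R}$, so it commutes with $U_R(s)$. Duhamel's formula therefore gives
$$\|(U(t)-U_R(t))\xi\|\le\sum_j\|D_j\|\int_0^t\|\phi(h_{j,s})\xi\|\,ds .$$
This holds first for finite-particle $\xi$, and then for $\xi\in D(N^{1/2})$ by continuity. Moreover
$$\|\phi(h)\xi\|\le2\|a(h)\xi\|+\|h\|_2\|\xi\|.$$
If $\xi\in\operatorname{Ran}\Gamma(1_{x<R})$, then $a(h_{j,s})\xi=0$, which proves the second bound.

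For the first bound, pair (11) with $h(\cdot+T)$. This gives
$$\|a(h)\psi_T\|\le\|h\|_2\|N^{1/2}\psi\|+\sum_j\|D_j\|\int_0^T|\langle h,\check g_j(\cdot-s)\rangle|\,ds\le C_\psi\|h\|_* ,$$
with $C_\psi$ independent of $T$. Take $h=h_{j,s}$ and integrate over $s$. ∎

### 5.4 Local relaxation

Define an isometry $\Theta_R:\tilde{\mathcal H}\to\tilde{\mathcal H}\otimes\tilde{\mathcal F}$ as follows. Factorize $\tilde{\mathcal H}=(\mathcal K\otimes\mathcal F_{<R})\otimes\mathcal F_{>R}$, and embed each Fock factor in its own copy of $\tilde{\mathcal F}$. Thus $\Theta_R$ moves the bosons in $x>R$ to the second copy. It satisfies
$$\Theta_RU_R(t)=(U_R(t)\otimes1)\Theta_R,\qquad\Theta_{R+t}\,e^{-itL}=(e^{-itL}\otimes e^{-itL})\Theta_R .$$
Since $\psi_{T+t}=e^{-itL}U(t)\psi_T$, the two bounds of Lemma 9 give
$$\big\|\Theta_{R+t}\psi_{T+t}-(e^{-it\tilde H}\otimes e^{-itL})\Theta_R\psi_T\big\|\le C_\psi\kappa(R),\qquad t,T\ge0.\tag{12}$$

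**Lemma 10.** $\displaystyle\lim_{R\to\infty}\limsup_{T\to\infty}\|((1-Q)\otimes1)\Theta_R\psi_T\|=0.$

*Proof.* By (11) and the definition of $\beta^\pm$,
$$\|(\mathsf b\psi_T)(x)-\beta^\pm(x)\psi_T\|=\|(\mathsf b\psi)(x-T)-\beta^\pm(x-T)\psi\|.$$
Use the minus sign for $x<0$ and the plus sign for $0<x<R$. Since $\beta^+=\beta^-+X$, we obtain for $T>R$
$$\|1_{x<R}(\mathsf b-\beta)\psi_T\|\le\|1_{x<R-T}(\mathsf b-\beta)\psi\|+\|X(\cdot)\psi\|_{L^2(-T,\,R-T)} .$$
By Lemma 7, the right side tends to zero as $T\to\infty$.

Now apply (8) in the first tensor factor of $\Theta_R\psi_T$. There $\mathsf b$ corresponds to $1_{x<R}\mathsf b$ acting on $\psi_T$. Hence
$$\limsup_{T\to\infty}\|((1-F_{p,n})\otimes1)\Theta_R\psi_T\|^2\le\big(\|(1-p)\beta\|+\|1_{x>R}\beta\|\big)^2+n^{-1}\|\beta\|^2 .$$
Given $\delta>0$, Lemma 7(a) therefore provides a single finite-rank projection $F$ and a number $R_0$ such that
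$$\limsup_{T\to\infty}\|((1-F)\otimes1)\Theta_R\psi_T\|\le\delta\qquad\text{for all }R\ge R_0 .$$

Put $F(t)=e^{it\tilde H}Fe^{-it\tilde H}$. Apply the last bound at $R+t$ and use (12). For each $t\ge0$ and $R\ge R_0$,
$$\limsup_{T\to\infty}\|((1-F(t))\otimes1)\Theta_R\psi_T\|\le\delta+C_\psi\kappa(R).$$
By Fatou's lemma, the same bound holds with $\overline F_\tau=\tau^{-1}\int_0^\tau F(t)\,dt$ in place of $F(t)$.

Since $F$ is compact, the RAGE theorem in its operator norm form [CFKS, §5.4] gives $\|(1-Q)\overline F_\tau\|\to0$ as $\tau\to\infty$. Writing $1-Q=(1-Q)(1-\overline F_\tau)+(1-Q)\overline F_\tau$, we conclude that
$$\limsup_{T\to\infty}\|((1-Q)\otimes1)\Theta_R\psi_T\|\le\delta+C_\psi\kappa(R).$$
Let $R\to\infty$ and then $\delta\to0$. ∎

### 5.5 Completeness

Let $\varphi_1,\dots,\varphi_q$ be an orthonormal basis of $\mathcal H_{\rm pp}$ consisting of eigenvectors. Below, $o(1)$ denotes a vector whose norm tends to zero as $R\to\infty$, uniformly in $t\ge0$.

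By Lemma 10 we can choose $T=T(R)$ such that
$$\Theta_R\psi_T=\sum_k\varphi_k\otimes\eta_k+o(1),\qquad\eta_k\in\mathcal F_{>R},\quad\|\eta_k\|\le1 .$$

The Weyl operators $W(h)$ with $h$ supported in $x>R$ span a strongly dense $*$-subalgebra of $B(\mathcal F_{>R})$. Apply Kaplansky's density theorem to $|\eta_k\rangle\langle\Omega|$. It gives finite linear combinations $B_k$ of these Weyl operators with
$$\|B_k\|\le1,\qquad\|B_k\Omega-\eta_k\|\le1/R .$$
We have $\Theta_RB_k=(1\otimes B_k)\Theta_R$ and $\Theta_R\varphi_k=\varphi_k\otimes\Omega+o(1)$. Since $\Theta_R$ is an isometry,
$$\psi_T=\sum_kB_k\varphi_k+o(1).$$

The $B_k$ commute with $U_R(t)$. Applying Lemma 9 to $\psi$ and to each $\varphi_k$, we find
$$U(t)\psi_T=U_R(t)\psi_T+o(1)=\sum_kB_kU_R(t)\varphi_k+o(1)=\sum_kB_kU(t)\varphi_k+o(1).$$
Thus, uniformly in $t\ge0$,
$$\psi_T=\sum_kU(t)^*B_kU(t)\varphi_k+o(1).\tag{13}$$

Split $h\in\tilde{\mathfrak h}$ into its positive and negative frequency parts $h_+$ and $h_-$. Then
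$$U(t)^*W(h)U(t)\varphi_k=W_t(h_+)\varphi_k\otimes W(h_-)\Omega .$$
By §5.1, this converges as $t\to\infty$ to a vector in $\mathcal R\otimes\mathcal F_-$.

Let $t\to\infty$ in (13) at fixed $R$, and project onto $\mathcal H=\mathcal H\otimes\Omega$. We obtain $\operatorname{dist}(\psi_{T(R)},\mathcal R)\to0$ as $R\to\infty$. Since $\mathcal R$ is invariant under the dynamics, this distance equals $\operatorname{dist}(\psi,\mathcal R)$. Hence $\psi\in\mathcal R$. Finally, $\mathcal D\cap D(N^{1/2})$ is dense, so $\mathcal R=\mathcal H$. ∎
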